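\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\IC}{\mathbb C}
\newcommand{\ree}{\mathbb R^{n+1}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\V}{\mathsf V}
\newcommand{\E}{\mathsf E}
\newcommand{\X}{\mathsf X}
\newcommand{\DD}{\mathbb D}
\newcommand{\dom}{\mathsf D}
\newcommand{\dhalf}{D_t^{1/2}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\BM}{\mathrm{BMO}^{-1}_{\mathrm{par}}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
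\renewcommand{\Re}{\operatorname{Re}}

\title[The parabolic Kato problem on arbitrary open sets]{The Kato square root problem for parabolic operators with distributional coefficients on arbitrary open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35K10, 47A60; Secondary: 35J25, 42B25}
\keywords{Kato square root problem, parabolic operator, Dirichlet condition, form boundedness, BMO, Carleson measure.}

\begin{document}

\begin{abstract}
We prove the Kato square root estimate for parabolic systems given by local coercive forms, with Dirichlet conditions on a cylinder over an arbitrary open set. Critical lower order terms and arbitrary nonnegative locally integrable potentials are allowed. The constants depend neither on the set nor on the potential. For coercive divergence form operators on the whole space, we show that the estimate holds if and only if the symmetric part of the coefficients is bounded and the divergence of the anti-symmetric part lies in a parabolic $\BMO^{-1}$ space. The elliptic estimate on arbitrary open sets is a corollary.
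\end{abstract}

\maketitle

\section{Introduction and the main results}

Let $O\subset\R^n$, $n\ge1$, be a nonempty open set and let $\Omega:=O\times\R$. This paper concerns the square roots of parabolic operators such as
\begin{equation}\label{op}
\cH=\partial_t-\Div_x(A(x,t)\nabla_x)+b(x,t)\cdot\nabla_x+q(x,t),
\end{equation}
acting on $\IC^N$-valued functions in $\Omega$, with Dirichlet conditions on $\partial O\times\R$. The coefficients are complex and may be distributions. The Kato problem asks whether the domain of $\sqrt\cH$ is the energy space. Abstract form theory cannot decide such questions, as McIntosh's counterexample \cite{Mc72} shows.

The elliptic problem on $\R^n$ with bounded coefficients was solved in \cite{AHLMcT}. For parabolic operators on $\ree$, it was solved by Nystr\"om \cite{N} when $A$ is bounded and independent of $t$, and by Auscher, Egert and Nystr\"om \cite{AEN} for bounded measurable $A$. A second order proof, which also covers spatial $A_2$ weights, is in \cite{AAEN}.

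Unbounded coefficients arise from divergence-free drifts, see \cite{SSSZ}. Escauriaza and Hofmann \cite{EH} treated elliptic operators with a real anti-symmetric part in $\BMO$. The closest predecessor of the present paper is the work of Ataei and Nystr\"om \cite{AN}, who proved
\begin{equation}\label{AN}
\|\sqrt\cH u\|_2\sim\|\nabla_xu\|_2+\|\dhalf u\|_2
\end{equation}
for $O=\R^n$, $N=1$, $b=0$, $q=0$ and $A=A_0+D$. There $A_0$ is bounded and elliptic, and $D\in L^\infty(\R,\BMO(\R^n))$ is real and anti-symmetric. Recent work in other directions includes $L^p$ bounds \cite{BEK} and kinetic operators \cite{Nkin}.

On proper open sets, the elliptic estimate has been proved for Lipschitz domains \cite{AT} and under much weaker geometric conditions in \cite{BEH,BHSTW}. Restricted classes of potentials are treated in \cite{Ba}. Ouhabaz \cite{Ou} studied parabolic operators on domains when the coefficients are piecewise H\"older continuous in $t$ of order greater than $1/2$.

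We remove all conditions on $O$, allow lower order terms, and determine the exact class of coefficients for which \eqref{AN} holds.

\subsection{Statement of our main results}
Fix any $W\in L^1_{\mathrm{loc}}(O)$ with $W\ge0$; the choice $W=0$ is allowed. Functions on $\Omega$ are extended by zero, and $\dhalf$ has the symbol $|\tau|^{1/2}$. We put
\[
\|u\|_\X^2:=\|\nabla_xu\|_2^2+\|W^{1/2}u\|_2^2,\qquad [u]^2:=\|u\|_\X^2+\|\dhalf u\|_2^2 .
\]
The energy space $\V$ is the closure of $C_0^\infty(\Omega;\IC^N)$ in the norm $([u]^2+\|u\|_2^2)^{1/2}$. Let $a$ be a sesquilinear form on $C_0^\infty(\Omega;\IC^N)$ such that, for some $c_1,c_2>0$,
\begin{gather}
a(u,v)=0\quad\text{if }\supp u\cap\supp v=\emptyset,\label{A1}\\
\Re a(u,u)\ge c_1\|u\|_\X^2,\label{A2}\\
|a(u,v)|\le c_2\bigl(\|u\|_\X[v]+[u]\|v\|_\X\bigr).\label{A3}
\end{gather}
The form of any operator $\cH-\partial_t$ as in \eqref{op} satisfies \eqref{A1}. Condition \eqref{A3} is weaker than the usual bound $|a(u,v)|\lesssim\|u\|_\X\|v\|_\X$. The form $\langle\partial_tu,v\rangle+a(u,v)$ extends continuously to $\V$ and defines an operator $\cH$ from $\V$ to its anti-dual $\V^*$.

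\begin{thm}\label{main}
Let $O$ and $W$ be arbitrary, and assume \eqref{A1}--\eqref{A3}. Then the part of $\cH$ in $L^2(\Omega;\IC^N)$ is maximal accretive, $\dom(\sqrt\cH)=\dom(\sqrt{\cH^*})=\V$, and
\[
\|\sqrt\cH u\|_2\sim\|\sqrt{\cH^*}u\|_2\sim\|\nabla_xu\|_2+\|\dhalf u\|_2+\|W^{1/2}u\|_2\qquad(u\in\V).
\]
The implicit constants depend only on $n,N,c_1,c_2$.
\end{thm}

For divergence form operators on $\ree$ the hypothesis \eqref{A3} is also necessary, and it can be read off from the coefficients. Write $\DD:=(\nabla_x,\dhalf)$. We say that a distribution $h$ on $\ree$ belongs to $\BM$ if there is a constant $C$ such that
\begin{equation}\label{bmo}
|h(\phi)|\le C|Q|^{1/2}\|\DD\phi\|_2
\end{equation}
for all parabolic cubes $Q$ and all $\phi\in C_0^\infty(Q)$. The least such $C$ is denoted by $\|h\|_*$. For matrix-valued distributions the condition is understood entry by entry.

\begin{thm}\label{sharp}
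Let $O=\R^n$ and $W=0$. Let $A_{ij}$, $1\le i,j\le n$, be $\IC^{N\times N}$-valued distributions on $\ree$, and assume that
$a(u,v):=\sum_{i,j}\langle A_{ij}\partial_ju,\partial_iv\rangle$
satisfies \eqref{A2}. Put
\[
A^s_{ij}:=\tfrac12(A_{ij}+A_{ji}),\qquad b_j:=-\tfrac12\sum_i\partial_i(A_{ij}-A_{ji}).
\]
The following are equivalent, where $u,v$ range over $C_0^\infty(\ree;\IC^N)$.
\begin{enumerate}
\item[(i)] There are a maximal accretive operator $T$ in $L^2$ and a constant $C$ such that $u\in\dom(\sqrt T)\cap\dom(\sqrt{T^*})$,
\[
\langle\sqrt Tu,\sqrt{T^*}v\rangle=\langle\partial_tu,v\rangle+a(u,v),\qquad \|\sqrt Tu\|_2+\|\sqrt{T^*}u\|_2\le C\|\DD u\|_2.
\]
\item[(ii)] $|a(u,v)|\le C\|\DD u\|_2\|\DD v\|_2$ for some $C$.
\item[(iii)] $A^s_{ij}\in L^\infty(\ree)$ and $b_j\in\BM$ for all $i,j$.
\item[(iv)] Condition \eqref{A3} holds for some $c_2$.
\end{enumerate}
In this case all conclusions of Theorem \ref{main} hold.
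\end{thm}

The coefficients of \cite{AN} form a proper subclass of those in (iii), see Subsection \ref{examples}. The equivalence of (ii) and (iii) is a parabolic counterpart of a theorem of Maz'ya and Verbitsky \cite{MV}.

Time-independent forms give an elliptic result.

\begin{cor}\label{elliptic}
Let $O$ and $W$ be arbitrary, and put $\|f\|_O^2:=\int_O(|\nabla f|^2+W|f|^2)$. Let $\mathfrak a$ be a sesquilinear form on $C_0^\infty(O;\IC^N)$ which vanishes on pairs with disjoint supports and satisfies
\[
\Re\mathfrak a(f,f)\ge c_1\|f\|_O^2,\qquad|\mathfrak a(f,g)|\le c_2\|f\|_O\|g\|_O.
\]
Let $\cL$ be the operator associated with its closure. Then $\dom(\sqrt\cL)$ is the form domain, and $\|\sqrt\cL f\|_2\sim\|f\|_O$ with constants depending only on $n,N,c_1,c_2$.
\end{cor}

In particular, $\dom(\sqrt{-\Div A\nabla})=H^1_0(O)$ for bounded elliptic $A$ and every open set $O$. For bounded coefficients and sectorial potentials, the statement of Corollary \ref{elliptic} was announced by Bailey and Ouhabaz in the preprint \cite{BO}, with a different argument. We do not know of a published version, and the later papers \cite{BEH,BHSTW} still impose geometric conditions. Nothing from \cite{BO} is used here.

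We do not treat Neumann conditions or degenerate weights. We also leave open whether, in the presence of lower order terms or of a boundary, \eqref{A3} can always be relaxed to $|a(u,v)|\lesssim[u][v]$.

\subsection{The proof of Theorem \ref{main}}
The resolvent bounds come from the hidden coercivity of Kaplan \cite{Kaplan}, as in \cite{N,AEN,AAEN,AN}. After that we use no off-diagonal estimates. Instead, for each parabolic cube $Q$, we measure by a number $\delta_Q(u)$ how far $u$ is from being a local solution in $Q$. The theorem reduces to $\sum_Q\delta_Q(u)^2\lesssim[u]^2$.

An estimate of the type introduced by Dorronsoro \cite{Do} lets us replace $u$ on each cube by an affine function. This leaves two coefficients: $\gamma_Q$, which comes from linear functions, and $\alpha_Q$, which comes from constants. In the setting of \cite{AN} constants are solutions and $\alpha_Q=0$. In our setting $\alpha_Q$ records the boundary, the potential and the lower order terms.

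We first prove that $\gamma_Q$ is a Carleson sequence on the cubes where $\alpha_Q$ is small. This uses the stopping time and sector decomposition of \cite{AHLMcT}, with a rapidly oscillating test function which makes the contribution of $\alpha_Q$ negligible.

The main new step is the trace inequality
\[
\sum_Q\frac{\alpha_Q}{|Q|}\iint_Q|u|^2\lesssim[u]^2 .
\]
It is easy for a family of disjoint cubes. To pass to all cubes, we construct a function of controlled energy which increases by at least one from each generation of a stopping time to the next, and we cut $u$ along wide level bands of this function. The resulting absorption is modelled on IMS localization \cite{Simon} and on Wannebo's proof of Hardy's inequality \cite{Wa}. We also use Maz'ya's truncation method \cite{Ma}.

\subsection{Organization of the paper}
Section \ref{prelim} contains notation and examples, and Section \ref{LP} two Littlewood--Paley estimates. The resolvents are constructed in Section \ref{form}. Section \ref{local} proves a Caccioppoli inequality, which is used in Section \ref{principal} to pass from resolvents to the numbers $\delta_Q$. Theorem \ref{main} and Corollary \ref{elliptic} are proved in Section \ref{proof}, and Theorem \ref{sharp} in Section \ref{proofsharp}.

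\section{Preliminaries}\label{prelim}

\subsection{Notation}
We write $\nabla=\nabla_x$ and $d:=n+2$. The standard basis of $\IC^N$ is $e_1,\dots,e_N$, and matrices carry the Hilbert--Schmidt inner product $\zeta\cdot\bar\xi$.

A \emph{cube} $Q$ of size $\ell(Q)=\ell$ is a translate of $[0,\ell)^n\times[0,\ell^2)$, so that $|Q|=\ell^d$. The spatial coordinate of its center is $x_Q$, the concentric cube of size $K\ell$ is $KQ$, and $(u)_Q$ is the average of $u$ over $Q$. When test functions are concerned, a cube stands for its interior. A function $\theta\in C_0^\infty(3Q)$ is a \emph{bump adapted to $Q$} if
\[
|\theta|+\ell|\nabla\theta|+\ell^2|\nabla^2\theta|+\ell^2|\partial_t\theta|\le1 .
\]

Let $\cQ_\ell$ be the family of all translates of $[0,\ell)^n\times[0,\ell^2)$ by vectors in $\frac\ell3\mathbb Z^n\times\frac{\ell^2}3\mathbb Z$. We fix a partition of unity $\{\eta_Q\}_{Q\in\cQ_\ell}$, with $0\le\eta_Q\in C_0^\infty(Q)$, obtained from a single function by translations and parabolic dilations. The union of the families $\cQ_{2^{-k}}$, $k\in\mathbb Z$, is the union of the $3^{n+1}$ shifted dyadic grids
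\[
\bigl\{2^{-k}\bigl([0,1)^n+j+(-1)^ky\bigr)\times4^{-k}\bigl([0,1)+m+s\bigr):\ k,m\in\mathbb Z,\ j\in\mathbb Z^n\bigr\},
\]
where $(y,s)\in\{0,\frac13,\frac23\}^{n+1}$. In each grid, two cubes are nested or disjoint, and each cube has $2^d$ children. Throughout, $\cD$ is any one of these grids. Sums over cubes run over $\cD$ unless otherwise indicated.

\subsection{Convention concerning constants}
The structural constants are $n,N,c_1,c_2$. Implicit constants in $\lesssim$ and $\sim$ depend only on them and on any parameter shown as a subscript. The hypotheses \eqref{A1}--\eqref{A3} are invariant under translations and parabolic dilations, with $O$ and $W$ transformed accordingly. We may therefore normalize a given cube to be $[0,1)^{n+1}$.

\subsection{The energy space}
We use the letter $\V$ for scalar functions as well. Let $\E$ be the space of $u\in L^2(\ree)$ with $\DD u\in L^2$, so that $\V\subset\E$. For $\lambda>0$ put
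\[
[u]_\lambda^2:=[u]^2+\lambda^{-2}\|u\|_2^2 .
\]
Plancherel's theorem gives
\begin{equation}\label{gag}
2\pi\|\dhalf u\|_2^2=\int_{\R^n}\int_\R\int_\R\frac{|u(x,t)-u(x,s)|^2}{|t-s|^2}\dd s\dd t\dd x .
\end{equation}

\begin{lem}\label{overlap}
Let $\{U_j\}$ be sets such that no point lies in more than $K$ of them.
\begin{enumerate}
\item[(i)] If finitely many $v_j\in\V$ vanish outside $U_j$, then $[\sum_jv_j]^2\le2K\sum_j[v_j]^2$.
\item[(ii)] If $\chi_j$ are Lipschitz functions supported in $U_j$ and $|\chi_j|+\lambda|\nabla\chi_j|+\lambda^2|\partial_t\chi_j|\le1$, then $\sum_j[\chi_ju]_\lambda^2\lesssim_K[u]_\lambda^2$ for $u\in\V$.
\end{enumerate}
\end{lem}

\begin{proof}
For given $x,t,s$, at most $2K$ indices contribute to the differences in \eqref{gag}. Thus (i) follows from the Cauchy--Schwarz inequality. For (ii), use the product rule, \eqref{gag}, and
\[
\sum_j|\chi_j(x,t)-\chi_j(x,s)|^2\le2K\min\{4,\lambda^{-4}|t-s|^2\}.\qedhere
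\]
\end{proof}

By mollification, Lipschitz functions with compact support in $\Omega$ belong to $\V$. Hence, by (ii), multiplication by a bounded Lipschitz function maps $\V$ into itself.

The Hilbert transform $H_t$, with symbol $i\operatorname{sgn}\tau$, is an isometry for $\|\cdot\|_2$, $\|\cdot\|_\X$ and $[\,\cdot\,]$, because $W$ does not depend on $t$. It preserves $\V$. Indeed, $\V$ is closed and invariant under time translations, and $H_t$ is a strong limit, for the norm $[\,\cdot\,]_1$, of convolutions in $t$ with integrable kernels.

\subsection{Examples of admissible coefficients}\label{examples}
Let $N=1$ and consider \eqref{op}. Suppose that $A$ is bounded and elliptic, that $|q|\le CW$ and $\Re q\ge cW$, and that $b\in\BM$ is real with $\Div_xb=0$. Then $\Re\langle b\cdot\nabla u,u\rangle=0$, and Lemma \ref{drift} below shows that \eqref{A1}--\eqref{A3} hold on every open set $O$.

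Two sufficient conditions for $b\in\BM$ are the following.

First, let $b=\Div_xD$ and $\sup_Q(|D-m_Q(t)|^2)_Q<\infty$, where $m_Q(t)$ is the spatial average of $D(\cdot,t)$ over the base of $Q$. Then \eqref{bmo} follows from an integration by parts. By the John--Nirenberg inequality, this covers $D\in L^\infty(\R,\BMO(\R^n))$, and hence the main theorem of \cite{AN}. It also covers $D$ in the parabolic $\BMO$ space of $\ree$.

Second, if $\sup_Q\ell(Q)^2(|b|^2)_Q<\infty$, then \eqref{bmo} follows from Poincar\'e's inequality. For example, let $n=2$ and $D_{12}=-D_{21}=g(t)\theta(x)$, with real $0\ne\theta\in C_0^\infty(\R^2)$ and real $g\in L^2(\R)\setminus L^\infty(\R)$. Then $\Div_xD\in\BM$, but $D\notin L^\infty(\R,\BMO(\R^2))$.

Theorem \ref{main} also allows critical terms without cancellation. If $n\ge3$, $|b|\le C|x|^{-1}$ and $|q|\le C|x|^{-2}$, then \eqref{A3} holds with $W=0$ by Hardy's inequality. No smallness is needed beyond \eqref{A2}.

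\section{Affine approximation and Littlewood--Paley estimates}\label{LP}

For $u\in\E$ and a cube $Q$ define
\[
p_Qu(x):=(u)_Q+(\nabla u)_Q(x-x_Q),\qquad\beta_Q(u):=\ell(Q)^{-1}\|u-p_Qu\|_{L^2(Q)} .
\]
The divergence theorem in $x$ and the trace inequality on the lateral boundary of $Q$ give, with $\ell=\ell(Q)$,
\begin{equation}\label{avgrad}
|Q|\,|(\nabla u)_Q|^2\lesssim\ell^{-2}\|u\|_{L^2(Q)}^2+\ell^{-1}\|u\|_{L^2(Q)}\|\nabla u\|_{L^2(Q)} .
\end{equation}

\begin{lem}\label{dorr}
If $u\in\E$ and $K\ge1$, then
\[
\sum_Q\ell(Q)^{-2}\|u-p_Qu\|_{L^2(KQ)}^2\lesssim_K\|\DD u\|_2^2.
\]
\end{lem}

\begin{proof}
Let $B_\ell(u)^2$ be the part of the sum with $\ell(Q)=\ell$. By \eqref{avgrad},
\[
B_\ell(u)\lesssim_K\ell^{-1}\|u\|_2+\ell^{-1/2}\|u\|_2^{1/2}\|\nabla u\|_2^{1/2}.
\]
In particular, $B_\ell$ is a continuous seminorm on $\E$. Both $u-p_Qu$ and its spatial gradient have mean zero on $Q$. Two applications of Poincar\'e's inequality on $KQ$ therefore give
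\[
B_\ell(u)\lesssim_K\ell\|\nabla^2u\|_2+\ell\|\partial_tu\|_2+\ell^2\|\partial_t\nabla u\|_2 .
\]
Write $u=\sum_ju_j$, where $\hat u_j$ is the restriction of $\hat u$ to $4^j\le|\xi|^2+|\tau|<4^{j+1}$. The two bounds yield
\[
B_\ell(u_j)\lesssim_K\min\{2^j\ell,(2^j\ell)^{-1/2}\}\|\DD u_j\|_2 .
\]
Young's inequality for sequences completes the proof.
\end{proof}

We use the local energy
\[
J_Q(u):=\|\nabla u\|_{L^2(Q)}^2+\sum_{R\subseteq Q}\beta_R(u)^2 .
\]
Its square root is a seminorm. For pairwise disjoint cubes $Q_j\in\cD$ we have
\begin{equation}\label{J}
\ell(Q)^{-2}\|u-(u)_Q\|_{L^2(Q)}^2\lesssim J_Q(u),\qquad\sum_jJ_{Q_j}(u)\lesssim\|\DD u\|_2^2 .
\end{equation}

\begin{lem}\label{bumps}
Let $\psi=\sum_Sc_S\theta_S$ be a finite sum, where $\theta_S$ is a bump adapted to $S\in\cD$. Put $\psi^Q:=\sum_{\ell(S)\le\ell(Q)}c_S\theta_S$. Then
\[
\|\DD\psi\|_2^2+\sum_Q\ell(Q)^{-2}\|\psi^Q\|_{L^2(Q)}^2\lesssim\sum_S|c_S|^2\ell(S)^{d-2}.
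\]
\end{lem}

\begin{proof}
Let $\psi_j$ and $a_j^2$ be the parts of $\psi$ and of the right-hand side with $\ell(S)=2^{-j}$. By bounded overlap,
\[
\|\psi_j\|_2\lesssim2^{-j}a_j,\qquad\|\nabla^2\psi_j\|_2+\|\partial_t\psi_j\|_2\lesssim2^ja_j.
\]
Plancherel's theorem gives $|\langle\DD\psi_i,\DD\psi_j\rangle|\lesssim2^{i-j}a_ia_j$ for $i\le j$, which bounds the first term. The second term equals
\[
\sum_i4^i\Bigl\|\sum_{j\ge i}\psi_j\Bigr\|_2^2\lesssim\sum_i\Bigl(\sum_{j\ge i}2^{i-j}a_j\Bigr)^2\lesssim\sum_ja_j^2.\qedhere
\]
\end{proof}

We also recall the dyadic Carleson embedding theorem. If $m_R\ge0$ and $\sum_{R\subseteq Q}m_R\le K|Q|$ for all $Q\in\cD$, then
\begin{equation}\label{CE}
\sum_Rm_R|(F)_R|^2\le4K\|F\|_2^2\qquad(F\in L^2).
\end{equation}

\section{The sesquilinear form and maximal accretivity}\label{form}

For $u,v\in\V$ we have $\langle\cH u,v\rangle=\langle H_t\dhalf u,\dhalf v\rangle+a(u,v)$. Hence
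\begin{equation}\label{bdd}
|\langle\cH u,v\rangle|\lesssim[u][v],\qquad\Re\langle\cH u,u\rangle\ge0 .
\end{equation}

\begin{lem}\label{LM}
For every $\lambda>0$, the operator $\lambda^{-2}+\cH:\V\to\V^*$ is invertible, and
\begin{equation}\label{res}
[u]_\lambda\lesssim\sup_{[v]_\lambda\le1}|\langle(\lambda^{-2}+\cH)u,v\rangle|\qquad(u\in\V).
\end{equation}
The same holds for $\cH^*$. The parts of $\cH$ and $\cH^*$ in $L^2(\Omega;\IC^N)$ are maximal accretive and adjoint to each other.
\end{lem}

\begin{proof}
Since $H_t$ is skew-adjoint, \eqref{A2} and \eqref{A3} give, for $\delta>0$,
\[
\Re\langle(\lambda^{-2}+\cH)u,(1+\delta H_t)u\rangle\ge\lambda^{-2}\|u\|_2^2+c_1\|u\|_\X^2+\delta\|\dhalf u\|_2^2-2\delta c_2\|u\|_\X[u].
\]
Moreover, $2c_2\|u\|_\X[u]\le(2c_2+2c_2^2)\|u\|_\X^2+\frac12\|\dhalf u\|_2^2$. For a small structural $\delta$, the left-hand side above is thus $\gtrsim[u]_\lambda^2$. As $1+\delta H_t$ is an isomorphism of $\V$, the Lax--Milgram lemma yields invertibility and \eqref{res}. For $\cH^*$, use $1-\delta H_t$.

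By \eqref{bdd} and surjectivity, the parts in $L^2$ are maximal accretive. Their resolvents are adjoint to each other, and hence so are the operators.
\end{proof}

Let $\cE_\lambda:=(1+\lambda^2\cH)^{-1}$, a contraction on $L^2(\Omega;\IC^N)$. For $v\in\V$ we have
\begin{equation}\label{resid}
\lambda^2\cH\cE_\lambda v=v-\cE_\lambda v=(\lambda^{-2}+\cH)^{-1}\cH v,\qquad[v-\cE_\lambda v]_\lambda\lesssim[v].
\end{equation}

For an open set $U\subset\ree$ and $f\in\V$, let $\|\cH f\|_U\in[0,\infty]$ be the $L^2$ norm of the distribution $\cH f$ in $U\cap\Omega$. By density,
\[
|\langle\cH f,\chi v\rangle|\le\|\cH f\|_U\|\chi v\|_2\qquad(\chi\in C_0^\infty(U),\ v\in\V)
\]
when this norm is finite. Locality takes the form
\begin{equation}\label{loc}
f=0\text{ a.e.\ in }U\quad\Longrightarrow\quad\|\cH f\|_U=0 .
\end{equation}
To see this, let $\phi\in C_0^\infty(U\cap\Omega)$, and let $\chi\in C_0^\infty(U)$ equal $1$ near $\supp\phi$. If test functions $f_k$ converge to $f$ in $\V$, then so do $(1-\chi)f_k$, and \eqref{A1} applies to these.

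Sections \ref{local}--\ref{proof} use only \eqref{bdd}, Lemma \ref{LM} and \eqref{loc}. They therefore apply equally to $\cH^*$.

\section{Local energy estimates}\label{local}

We have no product rule for $a$. The next lemma shows that locality is a sufficient substitute.

\begin{lem}\label{comm}
Let $0<\lambda\le r$, and let $\chi$ be real and smooth with $|\chi|+r|\nabla\chi|+r^2|\partial_t\chi|\le1$. Then
\[
|\langle\cH(\chi u),v\rangle-\langle\cH u,\chi v\rangle|\lesssim\frac\lambda r[u]_\lambda[v]_\lambda\qquad(u,v\in\V).
\]
\end{lem}

\begin{proof}
We may assume that $u,v$ are test functions. Decompose both with the partition of unity on $\cQ_\lambda$, and let $\chi_Q$ be the value of $\chi$ at the center of $Q$. By locality, the difference to be estimated equals
\[
\sum_{Q\cap R\ne\emptyset}\Bigl(\langle\cH((\chi-\chi_Q)\eta_Qu),\eta_Rv\rangle-\langle\cH(\eta_Qu),(\chi-\chi_Q)\eta_Rv\rangle\Bigr),
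\]
where $Q,R\in\cQ_\lambda$. The functions $\frac r\lambda(\chi-\chi_Q)\eta_Q$ and $\frac r\lambda(\chi-\chi_Q)\eta_R$, indexed by the intersecting pairs, satisfy the hypotheses of Lemma \ref{overlap} (ii) up to a constant. Now apply \eqref{bdd} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{lem}\label{cacc}
Let $U\subset\ree$ be open and $\ell>0$. Let $\chi\in C_0^\infty(U)$ satisfy $|\chi|+\ell|\nabla\chi|+\ell^2|\partial_t\chi|\lesssim1$, and suppose that the parabolic distance from $\supp\chi$ to $\ree\setminus U$ is $\gtrsim\ell$. Then
\[
[\chi f]_\ell\lesssim\ell^{-1}\|f\|_{L^2(U)}+\ell\|\cH f\|_U\qquad(f\in\V).
\]
\end{lem}

\begin{proof}
Normalize $\ell=1$ and denote the right-hand side by $Y$, which we may assume finite. Choose $\chi_j\in C_0^\infty(U)$, $j\ge0$, with values in $[0,1]$ and first derivatives $\lesssim2^j$, such that $\chi_0=1$ on $\supp\chi$ and $\chi_{j+1}=1$ near $\supp\chi_j$.

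Let $\lambda=\eps2^{-j}$ with $0<\eps<1$, and let $[v]_\lambda\le1$, so that $\|v\|_2\le\lambda$. By \eqref{loc},
\[
|\langle\cH(\chi_{j+1}f),\chi_jv\rangle|=|\langle\cH f,\chi_jv\rangle|\le\lambda Y.
\]
Lemma \ref{comm}, applied with the cutoff $\chi_j$ and $u=\chi_{j+1}f$, gives
\[
|\langle(\lambda^{-2}+\cH)(\chi_jf),v\rangle|\lesssim\lambda^{-1}Y+\eps[\chi_{j+1}f].
\]
By \eqref{res} we can fix a structural $\eps$ such that
\[
[\chi_jf]\le C2^jY+\tfrac14[\chi_{j+1}f].
\]
Lemma \ref{overlap} (ii) gives $[\chi_jf]\lesssim2^j[f]_1$, so $4^{-j}[\chi_jf]\to0$. Iteration yields $[\chi_0f]\lesssim Y$. Since $\chi f=\chi\chi_0f$, the lemma follows.
\end{proof}

\section{Local solutions and the principal part approximation}\label{principal}

For a cube $Q$ of size $\ell$ and $u\in L^2(Q;\IC^N)$, define
\[
\delta_Q(u)^2:=\inf_{f\in\V}\bigl\{\ell^{-2}\|u-f\|_{L^2(Q)}^2+\ell^2\|\cH f\|_Q^2\bigr\}.
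\]
The norm of $u-f$ is taken over all of $Q$, including the part outside $\Omega$. The number $\delta_Q(u)$ is the distance from $(\ell^{-1}u,0)$ to a linear subspace of $L^2(Q)\oplus L^2(Q\cap\Omega)$. Thus $\delta_Q$ is a seminorm and $\delta_Q^2$ is a Hermitian quadratic form. The competitors $0$ and $f$ show that
\begin{equation}\label{triv}
\delta_Q(u)\le\ell^{-1}\|u\|_{L^2(Q)},\qquad\sum_{R\subseteq Q}\delta_R(f)^2\le2\ell^2\|\cH f\|_Q^2\quad(f\in\V).
\end{equation}

\begin{lem}\label{patch}
If $u\in C_0^\infty(\Omega;\IC^N)$ and $\ell\le\lambda\le2\ell$, then
\[
\|\lambda\cH\cE_\lambda u\|_2^2\lesssim\sum_{Q\in\cQ_\ell}\delta_Q(u)^2 .
\]
\end{lem}

\begin{proof}
All cubes in this proof belong to $\cQ_\ell$. Let $\eps>0$. For the finitely many $Q$ which meet $\supp u$, choose $f_Q\in\V$ with
\[
m_Q:=\ell^{-1}\|u-f_Q\|_{L^2(Q)}+\ell\|\cH f_Q\|_Q\le2\delta_Q(u)+\eps .
\]
For the other cubes take $f_Q=0$ and $m_Q=0$. Put $f:=\sum_Q\eta_Qf_Q\in\V$ and $m^2:=\sum_Qm_Q^2$. Then $\|u-f\|_2\lesssim\ell m$.

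Let $\tilde\eta_R\in C_0^\infty(R)$ equal $1$ near $\supp\eta_R$, again obtained from a single function. For a test function $v$, \eqref{loc} gives
\[
\langle\cH f,v\rangle=\sum_R\langle\cH f_R,\eta_Rv\rangle+\sum_{Q\cap R\ne\emptyset}\langle\cH(\tilde\eta_R\eta_Q(f_Q-f_R)),\eta_Rv\rangle .
\]
The terms of the first sum are bounded by $m_R[\eta_Rv]_\ell$. Lemma \ref{cacc} in $Q\cap R$ gives $[\tilde\eta_R\eta_Q(f_Q-f_R)]\lesssim m_Q+m_R$. By \eqref{bdd} and Lemma \ref{overlap} (ii), we obtain $|\langle\cH f,v\rangle|\lesssim m[v]_\lambda$.

Now \eqref{res} and the identity in \eqref{resid} yield $\|\lambda\cH\cE_\lambda f\|_2\lesssim m$. Also,
\[
\|\lambda\cH\cE_\lambda(u-f)\|_2\le2\lambda^{-1}\|u-f\|_2\lesssim m.
\]
Let $\eps\to0$.
\end{proof}

The principal part of $\delta_Q$ is described by
\[
\alpha_Q:=\sum_{i=1}^N\delta_Q(e_i)^2,\qquad\gamma_Q:=\max_{\xi\in\IC^{N\times n},\,|\xi|=1}\delta_Q\bigl(\xi(x-x_Q)\bigr)^2 .
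\]
By \eqref{triv}, $\alpha_Q\lesssim\ell(Q)^{d-2}$ and $\gamma_Q\lesssim|Q|$. Fix a maximizer $\xi_Q$. It is a top eigenvector of a nonnegative Hermitian form. Hence, for $\zeta\in\IC^{N\times n}$ and $z\in\IC^N$,
\begin{equation}\label{eig}
\gamma_Q^{1/2}|\zeta\cdot\bar\xi_Q|\le\delta_Q\bigl(\zeta(x-x_Q)\bigr)\le\gamma_Q^{1/2}|\zeta|,\qquad\delta_Q(z)\le\alpha_Q^{1/2}|z|.
\end{equation}

\begin{lem}\label{pp}
For $f\in\V$,
\begin{align}
\delta_Q(f)&\le\beta_Q(f)+\alpha_Q^{1/2}|(f)_Q|+\gamma_Q^{1/2}|(\nabla f)_Q|,\label{pp1}\\
\gamma_Q^{1/2}|(\nabla f)_Q\cdot\bar\xi_Q|&\le\delta_Q(f)+\beta_Q(f)+\alpha_Q^{1/2}|(f)_Q|.\label{pp2}
\end{align}
If $F_1,\dots,F_N\in\V$ satisfy $\sum_i|(F_i)_Q-e_i|^2\le1/4$, then
\begin{equation}\label{pp3}
\alpha_Q\le12\sum_i\bigl(\delta_Q(F_i)^2+\beta_Q(F_i)^2+\gamma_Q|(\nabla F_i)_Q|^2\bigr).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{triv}, $\delta_Q(f-p_Qf)\le\beta_Q(f)$. The triangle inequality and \eqref{eig} give \eqref{pp1} and \eqref{pp2}. They also give
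\[
\delta_Q(e_i)\le\delta_Q(F_i)+\beta_Q(F_i)+\gamma_Q^{1/2}|(\nabla F_i)_Q|+\alpha_Q^{1/2}|(F_i)_Q-e_i| .
\]
Take $\ell^2$ norms in $i$ and absorb the last term to obtain \eqref{pp3}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

We first reduce the theorem to the quadratic estimate
\begin{equation}\label{quad}
\int_0^\infty\|\lambda\cH\cE_\lambda u\|_2^2\frac{\mathrm d\lambda}\lambda\lesssim[u]^2\qquad(u\in\V)
\end{equation}
and its analogue for $\cH^*$. We use the following facts about a maximal accretive operator $T$ in a Hilbert space, see \cite{Mc86} and \cite[Chapters 3 and 7]{Haase}. The space $\dom(T)$ is a core for $\sqrt T$, we have $(\sqrt T)^*=\sqrt{T^*}$, and, with absolute constants,
\[
\|\sqrt Tu\|^2\sim\int_0^\infty\|\lambda T(1+\lambda^2T)^{-1}u\|^2\frac{\mathrm d\lambda}\lambda\qquad(u\in\dom(\sqrt T)).
\]

Assume \eqref{quad}. Then $\|\sqrt\cH u\|_2\lesssim[u]$ for $u\in\dom(\cH)$. If $u\in\V$, then $\cE_\lambda u\to u$ in $L^2$ as $\lambda\to0$, and $[\cE_\lambda u]\lesssim[u]$ by \eqref{resid}. The graph of $\sqrt\cH$ is weakly closed, so $u\in\dom(\sqrt\cH)$ and $\|\sqrt\cH u\|_2\lesssim[u]$. The same holds for $\cH^*$.

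For $u\in\dom(\cH)$ and $v\in\V$ it follows that
\begin{equation}\label{fact}
\langle\cH u,v\rangle=\langle\sqrt\cH u,\sqrt{\cH^*}v\rangle,
\end{equation}
and so $|\langle\cH u,v\rangle|\lesssim\|\sqrt\cH u\|_2[v]$. By \eqref{res}, $[u]\lesssim\lambda^{-1}\|u\|_2+\|\sqrt\cH u\|_2$. Letting $\lambda\to\infty$ gives $[u]\lesssim\|\sqrt\cH u\|_2$. Since $\dom(\cH)$ is a core and $\V$ is complete, $\dom(\sqrt\cH)=\V$ with the asserted equivalence, and \eqref{fact} extends to all $u\in\V$. The argument for $\cH^*$ is symmetric.

\subsection{Reduction of \eqref{quad} to a Carleson estimate and a trace inequality}
Given $\eps_0\in(0,1)$, call a cube $Q$ \emph{thin} if $\alpha_Q\le\eps_0\ell(Q)^{d-2}$.

\begin{lem}\label{carleson}
There is a structural $\eps_0\in(0,1)$ such that
\[
\sum_{R\subseteq Q,\ R\text{ thin}}\gamma_R\lesssim|Q|\qquad(Q\in\cD).
\]
\end{lem}

\begin{lem}\label{trace}
If $u\in C_0^\infty(\Omega;\IC^N)$, then $\sum_Q\alpha_Q(|u|^2)_Q\lesssim[u]^2$.
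\end{lem}

Grant these lemmas, and let $u\in C_0^\infty(\Omega;\IC^N)$. If $Q$ is not thin, then \eqref{triv} gives
\[
\delta_Q(u)^2\le\ell(Q)^{d-2}(|u|^2)_Q\le\eps_0^{-1}\alpha_Q(|u|^2)_Q.
\]
If $Q$ is thin, we use \eqref{pp1}. Together,
\[
\sum_Q\delta_Q(u)^2\lesssim\sum_Q\beta_Q(u)^2+\sum_Q\alpha_Q(|u|^2)_Q+\sum_{Q\text{ thin}}\gamma_Q|(\nabla u)_Q|^2\lesssim[u]^2,
\]
by Lemmas \ref{dorr}, \ref{trace}, \ref{carleson} and \eqref{CE}. Summing over the $3^{n+1}$ grids and applying Lemma \ref{patch}, we obtain \eqref{quad} for test functions. Fatou's lemma extends it to $\V$. It remains to prove the two lemmas.

\subsection{Test functions and the Carleson estimate}

\begin{proof}[Proof of Lemma \ref{carleson}]
Fix a unit matrix $\xi\in\IC^{N\times n}$ and a thin cube $Q$, normalized to be $[0,1)^{n+1}$. We will choose $M\ge1$ first, and then $\eps_0$ and $r=2^{-m}\le1/8$. Until this is done, implicit constants are independent of these parameters.

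\smallskip\noindent\emph{Step 1: the test functions.}
Let $Q':=[\frac14,\frac12)^n\times[\frac14,\frac5{16})$, a dyadic subcube of $Q$. Choose near-minimizers for the numbers $\delta_Q(e_i)$, and multiply them by a fixed function in $C_0^\infty(Q)$ which equals $1$ on $Q'$. By Lemma \ref{cacc} and \eqref{loc}, we obtain $F_1,\dots,F_N\in\V$ with
\begin{equation}\label{Fi}
[F_i]_1+\|\cH F_i\|_{Q'}\lesssim1,\qquad\sum_i\|F_i-e_i\|_{L^2(Q')}^2\le2\eps_0 .
\end{equation}
Let $w$ be the first component of $F_1$. Define the Lipschitz function
\[
P(x):=\xi\bigl(\dist(x_1,2r\mathbb Z),\dots,\dist(x_n,2r\mathbb Z)\bigr)^{\top}\in\IC^N .
\]
Then $|P|\lesssim r$ and $|\nabla P|\le1$. Let $G$ be the union of the dyadic cubes of size $r$ in $Q'$ on which all $n$ distance functions are increasing. On $G$ we have $\nabla P=\xi$, and $|G|=2^{-n}|Q'|$.

Put
\[
v:=wP\in\V,\qquad f:=\cE_{r^2}v,\qquad g:=v-f .
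\]
As $P$ does not depend on $t$, we have $[v]\lesssim1$ and $\|v\|_2\lesssim r$. By \eqref{resid},
\begin{equation}\label{fg}
[f]+[g]\lesssim1,\qquad\|g\|_2\lesssim r^2,\qquad\|f\|_2\lesssim r,\qquad\|\cH f\|_2\lesssim r^{-2}.
\end{equation}
On $G$ we have $\nabla f-\xi=(w-1)\xi+P\otimes\nabla w-\nabla g$. Summing \eqref{avgrad} over the cubes of size $r$ in $G$ gives $|\iint_G\nabla g|\lesssim r^{1/2}$. Hence $|\iint_G(\nabla f-\xi)|\lesssim\eps_0^{1/2}+r^{1/2}$. For small $\eps_0$ and $r$, therefore,
\begin{equation}\label{accr}
\Re\iint_G\nabla f\cdot\bar\xi\ge\tfrac34|G| .
\end{equation}

\smallskip\noindent\emph{Step 2: the stopping time.}
Set
\[
\Phi:=|\nabla f|^2+r^{-2}|f|^2+\sum_i\bigl(|\nabla F_i|^2+\eps_0^{-1}|F_i-e_i|^2\bigr).
\]
By \eqref{Fi} and \eqref{fg}, $\iint_G\Phi\le C_0$ with $C_0$ structural. Select the maximal dyadic cubes $R\subset G$ for which
\[
\Re\,(\nabla f)_R\cdot\bar\xi<\tfrac12\qquad\text{or}\qquad(\Phi)_R>M^2 .
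\]
Let $B_1$ be the union of the selected cubes of the first kind, and $B_2$ the union of the others. Then $|B_2|\le C_0M^{-2}$, and \eqref{accr} gives
\[
\tfrac34|G|\le\tfrac12|B_1|+C_0^{1/2}|G\setminus B_1|^{1/2}.
\]
Thus $|G\setminus B_1|\ge2\sigma$, where $\sigma:=|G|^2/(32C_0)$. Fix $M$ so that $C_0M^{-2}\le\sigma$. Then
\begin{equation}\label{ample}
|G\setminus(B_1\cup B_2)|\ge\sigma .
\end{equation}

Call a dyadic cube $R\subset G$ \emph{good} if it is not contained in a selected cube and $|\xi_R-\xi|\le1/(4M)$. For a good cube,
\begin{gather*}
|(\nabla f)_R\cdot\bar\xi_R|\ge\tfrac14,\qquad|(f)_R|\le Mr,\\
\sum_i|(\nabla F_i)_R|^2\le M^2,\qquad\sum_i|(F_i)_R-e_i|^2\le\eps_0M^2 .
\end{gather*}
Fix $\eps_0$ and $r$ so that \eqref{accr} holds, $\eps_0M^2\le1/4$ and $576M^4r^2\le1/2$. These choices are structural and independent of $\xi$. By \eqref{pp2} and \eqref{pp3},
\begin{align*}
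\gamma_R&\le48\bigl(\delta_R(f)^2+\beta_R(f)^2+M^2r^2\alpha_R\bigr),\\
\alpha_R&\le12\sum_i\bigl(\delta_R(F_i)^2+\beta_R(F_i)^2\bigr)+12M^2\gamma_R .
\end{align*}
Insert the second inequality into the first and absorb $\gamma_R$. Summing with the help of \eqref{triv}, Lemma \ref{dorr}, \eqref{Fi} and \eqref{fg}, we find
\begin{equation}\label{good}
\sum_{R\text{ good}}\gamma_R\lesssim1 .
\end{equation}

\smallskip\noindent\emph{Step 3: iteration.}
Let $\mathcal G\subset\cD$ be a finite nonempty family of thin cubes $R$ with $|\xi_R-\xi|\le1/(4M)$. Put
\[
K:=\max_{Q\in\mathcal G}\frac1{|Q|}\sum_{R\in\mathcal G,\ R\subseteq Q}\gamma_R .
\]
By passing to maximal cubes of $\mathcal G$, we see that the last sum is at most $K|Q|$ for every $Q\in\cD$.

Apply Steps 1 and 2 to a cube $Q\in\mathcal G$ which attains the maximum. The subcubes of size greater than $r$ contribute $\lesssim m$, since $\gamma_R\lesssim|R|$. Every other cube of $\mathcal G$ in $Q$ is good, or lies in a selected cube, or lies in a dyadic cube of size $r$ in $Q\setminus G$. The cubes of the last two types are disjoint, and by \eqref{ample} their total measure is at most $1-\sigma$. With \eqref{good}, this gives $K\le C+(1-\sigma)K$. Hence $K\lesssim1$, uniformly in $\mathcal G$.

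Finally, let $\xi$ run through a finite $1/(4M)$-net of the unit sphere.
\end{proof}

\subsection{The trace inequality}
From now on $\eps_0$ is fixed. For $Q\in\cD$ of size $\ell$ define
\begin{equation}\label{nu}
\nu_Q:=\sum_{i=1}^N\inf_{F\in\V}\bigl\{\ell^{-2}\|F-e_i\|_{L^2(Q)}^2+\ell^2\|\cH F\|_Q^2+J_Q(F)\bigr\}.
\end{equation}
Then $\alpha_Q\le\nu_Q\le N\ell^{d-2}$. The number $\nu_Q$ plays the role of a capacity. It obeys a trace inequality on disjoint cubes.

\begin{lem}\label{layer}
If $v\in\V$ is scalar and $Q_j\in\cD$ are pairwise disjoint, then
\[
\sum_j\nu_{Q_j}|(v)_{Q_j}|^2\lesssim[v]^2 .
\]
\end{lem}

\begin{proof}
We may assume that the family is finite and that $(v)_{Q_j}\ne0$ for all $j$. Fix $i$, write $\ell_j=\ell(Q_j)$, and put
\[
B_j:=\sup\{|\langle\cH(ve_i),\phi\rangle|:\ \phi\in C_0^\infty(Q_j\cap\Omega;\IC^N),\ [\phi]\le1\}.
\]
Choose $\phi_j\in C_0^\infty(Q_j\cap\Omega;\IC^N)$ with $[\phi_j]\le B_j$ and $\langle\cH(ve_i),\phi_j\rangle\ge B_j^2/2$. Testing against $\sum_j\phi_j$ and using \eqref{bdd} and Lemma \ref{overlap} (i), we get $\sum_jB_j^2\lesssim[v]^2$.

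By the Hahn--Banach theorem, there is $\Psi_j\in\V^*$ which agrees with $\cH(ve_i)$ on $C_0^\infty(Q_j\cap\Omega;\IC^N)$ and satisfies $|\langle\Psi_j,\phi\rangle|\le B_j[\phi]_{\ell_j}$ on $\V$. Let $g_j:=(\ell_j^{-2}+\cH)^{-1}\Psi_j$. Then
\[
[g_j]_{\ell_j}\lesssim B_j,\qquad\cH(ve_i-g_j)=\ell_j^{-2}g_j\quad\text{in }Q_j\cap\Omega .
\]
Use $F=(ve_i-g_j)/(v)_{Q_j}$ as a competitor in \eqref{nu}. By \eqref{J}, the $i$-th term of $\nu_{Q_j}|(v)_{Q_j}|^2$ is
\[
\lesssim J_{Q_j}(v)+[g_j]_{\ell_j}^2\lesssim J_{Q_j}(v)+B_j^2.
\]
Sum over $j$, using \eqref{J} once more, and then over $i$.
\end{proof}

The next lemma is the central step. It passes from disjoint cubes to all cubes.

\begin{lem}\label{cap}
Let $0<\kappa\le1$, and let $w\in\V$ be scalar with $0\le w\le1$. Then
\[
\sum_{Q:\,(w)_Q\ge\kappa}\alpha_Q\lesssim_\kappa[w]^2 .
\]
\end{lem}

\begin{proof}
Let $\cF$ be a finite nonempty family of cubes with $(w)_Q\ge\kappa$, and let $\eps>0$. For $Q\in\cF$, choose competitors $F_1^Q,\dots,F_N^Q$ in \eqref{nu} whose total cost is at most $\nu'_Q:=\nu_Q+\eps/\#\cF$.

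\smallskip\noindent\emph{Step 1: a stopping time.}
Let $\rho>0$ be a small structural constant, chosen below. We define a family $\mathcal T\subset\cF$ of \emph{top cubes} recursively. The maximal cubes of $\cF$ are top cubes. If $Q$ is a top cube, its \emph{successors} are the maximal cubes $R\in\cF$, $R\subsetneq Q$, for which
\begin{equation}\label{stop}
\max_i\|p_RF_i^Q-e_i\|_{L^\infty(R)}>\rho ,
\end{equation}
and these are again top cubes. Let $\mathcal S(Q)$ consist of the dyadic subcubes of $Q$, including $Q$, which are not contained in a successor of $Q$. The families $\mathcal S(Q)$, $Q\in\mathcal T$, are pairwise disjoint and cover $\cF$. Put
\[
\Sigma:=\sum_{Q\in\mathcal T}\nu_Q .
\]

Let $R\in\cF\cap\mathcal S(Q)$ with $R\ne Q$, and write $F_i=F_i^Q$. Since \eqref{stop} fails,
\[
|(F_i)_R-e_i|\le\rho,\qquad\ell(R)|(\nabla F_i)_R|\lesssim\rho.
\]
Thus \eqref{pp3} applies to $R$ if $N\rho^2\le1/4$. If $R$ is not thin, then
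\[
\gamma_R|(\nabla F_i)_R|^2\lesssim\rho^2\ell(R)^{d-2}\le\rho^2\eps_0^{-1}\alpha_R .
\]
We fix $\rho$ so small that these terms can be absorbed into the left-hand side of \eqref{pp3}. For the thin cubes, Lemma \ref{carleson} and \eqref{CE} give
\[
\sum_{R\subseteq Q,\ R\text{ thin}}\gamma_R|(\nabla F_i)_R|^2\lesssim\|\nabla F_i\|_{L^2(Q)}^2\le\nu'_Q .
\]
The terms $\delta_R(F_i)^2$ and $\beta_R(F_i)^2$ have sum $\lesssim\nu'_Q$, by \eqref{triv} and the definition of $J_Q$. Since also $\alpha_Q\le\nu_Q$, we conclude that
\begin{equation}\label{step1}
\sum_{R\in\cF}\alpha_R\lesssim\Sigma+\eps .
\end{equation}

\smallskip\noindent\emph{Step 2: a function which separates the generations.}
Let $Q\in\mathcal T$, and let $S\in\mathcal S(Q)$ contain a cube of $\cF$. Put
\[
\tilde c_S:=\max_i\ \max_{S'\text{ child of }S}\|p_{S'}F_i^Q-p_SF_i^Q\|_{L^\infty(S')}.
\]
When $S=Q$, add $\max_i\|p_QF_i^Q-e_i\|_{L^\infty(Q)}$ to this number. Set $c_S:=\min\{1,\tilde c_S/\rho\}$, and set $c_S:=0$ for all other cubes. Only finitely many $c_S$ are nonzero.

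For affine functions $p$ we have $\|p\|^2_{L^\infty(S)}\lesssim|S|^{-1}\|p\|^2_{L^2(S)}$. Hence
\[
\tilde c_S^2\ell(S)^{d-2}\lesssim\sum_i\Bigl(\beta_S(F_i^Q)^2+\sum_{S'\text{ child of }S}\beta_{S'}(F_i^Q)^2\Bigr),
\]
with the additional term $\sum_i\ell(Q)^{-2}\|F_i^Q-e_i\|_{L^2(Q)}^2$ on the right when $S=Q$. Consequently,
\[
\sum_Sc_S^2\ell(S)^{d-2}\lesssim\Sigma+\eps.
\]
If $R$ is a successor of $Q$, then all cubes $S$ with $R\subsetneq S\subseteq Q$ belong to $\mathcal S(Q)$. Telescoping in \eqref{stop} gives
\begin{equation}\label{gain}
\sum_{R\subsetneq S\subseteq Q}c_S\ge1 .
\end{equation}

Let $\theta_S\in C_0^\infty(3S)$ be translates and dilates of one function, with $0\le\theta_S\le1$ and $\theta_S=1$ on $S$. Define
\[
\psi:=\sum_Sc_S\theta_S,\qquad\psi^Q:=\sum_{\ell(S)\le\ell(Q)}c_S\theta_S,\qquad\psi_Q:=\psi-\psi^Q .
\]
By Lemma \ref{bumps},
\begin{equation}\label{psi}
\|\DD\psi\|_2^2+\sum_Q\ell(Q)^{-2}\|\psi^Q\|_{L^2(Q)}^2\lesssim\Sigma+\eps .
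\end{equation}
Since $c_S\le1$, the cubes $S$ of size $2^j\ell(Q)$ contribute $\lesssim2^{-j}$ to the oscillation of $\psi_Q$ on $Q$. This oscillation is therefore bounded by a structural constant.

For $Q\in\mathcal T$, let $k(Q)$ be the integer part of $\inf_Q\psi_Q$. If $R$ is a successor of $Q$, then \eqref{gain} shows that $\psi_R\ge\psi_Q+1$ on $R$, and so $k(R)\ge k(Q)+1$. Two distinct top cubes which intersect are joined by a chain of successors. Hence each family
\[
\mathcal T_k:=\{Q\in\mathcal T:k(Q)=k\}
\]
consists of pairwise disjoint cubes. Moreover, with $C_1\ge1$ structural,
\begin{equation}\label{band}
0\le\psi-k\le C_1+\psi^Q\qquad\text{on }Q\in\mathcal T_k .
\end{equation}

\smallskip\noindent\emph{Step 3: localization to level bands.}
Let $L\ge2C_1/\kappa$. For $k\in\mathbb Z$ define
\[
\zeta_k:=\bigl(1-|\psi-k|/L\bigr)_+,\qquad v_k:=w\zeta_k\in\V .
\]
At each point, at most $2L+1$ of the functions $\zeta_k$ are nonzero. Therefore $\sum_k\zeta_k^2\lesssim L$, $\sum_k|\nabla\zeta_k|^2\lesssim L^{-1}|\nabla\psi|^2$ almost everywhere, and
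\[
\sum_k|\zeta_k(x,t)-\zeta_k(x,s)|^2\lesssim L^{-1}|\psi(x,t)-\psi(x,s)|^2 .
\]
As $0\le w\le1$, the product rule and \eqref{gag} yield
\begin{equation}\label{IMS}
\sum_k[v_k]^2\lesssim L[w]^2+L^{-1}\|\DD\psi\|_2^2 .
\end{equation}

Let $Q\in\mathcal T_k$. We have $w-v_k\le|\psi-k|/L$, so \eqref{band} gives
\[
\kappa\le(w)_Q\le(v_k)_Q+\frac\kappa2+L^{-1}(\psi^Q)_Q .
\]
Since $\nu_Q\lesssim\ell(Q)^{d-2}$, it follows that
\[
\kappa^2\nu_Q\lesssim\nu_Q(v_k)_Q^2+L^{-2}\ell(Q)^{-2}\|\psi^Q\|_{L^2(Q)}^2 .
\]
Sum over $Q\in\mathcal T_k$ using Lemma \ref{layer}, and then over $k$ using \eqref{IMS} and \eqref{psi}. The result is
\[
\kappa^2\Sigma\lesssim L[w]^2+L^{-1}(\Sigma+\eps),
\]
with a constant independent of $L$. The number $\Sigma$ is finite. Choosing $L$ large in terms of $\kappa$ and the structural constants, we obtain $\Sigma\lesssim_\kappa[w]^2+\eps$. Insert this into \eqref{step1}, let $\eps\to0$, and take the supremum over $\cF$.
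\end{proof}

\begin{proof}[Proof of Lemma \ref{trace}]
For $j\in\mathbb Z$, let $T_j(s):=\min\{1,(2^{-j}s-1)_+\}$ and $w_j:=T_j(|u|)$. The function $w_j$ is Lipschitz with compact support in $\Omega$, so it lies in $\V$. The functions $2^jT_j$ are nondecreasing, and $\sum_j2^jT_j(s)=s$ for $s\ge0$. Hence $\sum_j4^j|T_j(s)-T_j(s')|^2\le|s-s'|^2$, and by \eqref{gag},
\begin{equation}\label{trunc}
\sum_j4^j[w_j]^2\le[u]^2 .
\end{equation}

An affine function $p$ satisfies $\sup_Q|p|^2\lesssim(|p|^2)_Q$. So there is a structural $c_0>0$ such that $|p|\ge\frac12(|p|^2)_Q^{1/2}$ on a subset of $Q$ of measure at least $c_0|Q|$.

Put $m_Q:=(|u|^2)_Q^{1/2}$. Suppose first that $(|u-p_Qu|^2)_Q\ge\frac{c_0}{128}m_Q^2$. Then
\[
\alpha_Qm_Q^2\lesssim\ell(Q)^{d-2}m_Q^2\lesssim\beta_Q(u)^2,
\]
and these cubes are handled by Lemma \ref{dorr}.

For any other cube, $m_Q>0$ and $(|p_Qu|^2)_Q^{1/2}\ge m_Q/2$. Thus $|p_Qu|\ge m_Q/4$ on a subset of measure at least $c_0|Q|$. By Chebyshev's inequality, $|u|\ge m_Q/8$ on a subset of measure at least $c_0|Q|/2$. Choose $j$ with $2^{j+4}\le m_Q<2^{j+5}$. Then $w_j=1$ on that subset, so $(w_j)_Q\ge c_0/2$. By Lemma \ref{cap} and \eqref{trunc}, these cubes contribute
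\[
\lesssim\sum_j4^j\sum_{Q:\,(w_j)_Q\ge c_0/2}\alpha_Q\lesssim\sum_j4^j[w_j]^2\le[u]^2 .\qedhere
\]
\end{proof}

This completes the proof of Theorem \ref{main}.

\subsection{Proof of Corollary \ref{elliptic}}
The form $a(u,v):=\int_\R\mathfrak a(u(\cdot,t),v(\cdot,t))\dd t$ satisfies \eqref{A1}--\eqref{A3}. After a Fourier transform in $t$, the operator $\cE_\lambda$ acts as $(1+\lambda^2(i\tau+\cL))^{-1}$, which is bounded and norm continuous in $\tau$.

Let $f\in C_0^\infty(O;\IC^N)$ and $\phi\in C_0^\infty(\R)$ with $\|\phi\|_2=1$. Put $u_\eps(x,t):=\eps^{1/2}\phi(\eps t)f(x)$. As $\eps\to0$,
\[
[u_\eps]\to\|f\|_O,\qquad\|\lambda\cH\cE_\lambda u_\eps\|_2\to\|\lambda\cL(1+\lambda^2\cL)^{-1}f\|_2 .
\]
By \eqref{quad}, Fatou's lemma and density, the analogue of \eqref{quad} holds for $\cL$ on its form domain. The same is true for $\cL^*$. The argument at the beginning of this section now gives the corollary, with the ordinary Lax--Milgram lemma in place of Lemma \ref{LM}.\qed

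\section{Proof of Theorem \ref{sharp}}\label{proofsharp}

The following lemma takes the place of the div-curl lemma of \cite{CLMS} used in \cite{EH,AN}. Its proof is a paraproduct argument.

\begin{lem}\label{drift}
Let $b_1,\dots,b_n\in\BM$ be scalar, with $\sum_j\partial_jb_j=0$. Then, for $u,v\in C_0^\infty(\ree)$,
\[
\Bigl|\sum_jb_j(v\,\partial_ju)\Bigr|\lesssim\max_j\|b_j\|_*\bigl(\|\nabla u\|_2\|\DD v\|_2+\|\DD u\|_2\|\nabla v\|_2\bigr).
\]
\end{lem}

\begin{proof}
Normalize $\max_j\|b_j\|_*=1$. Fix an even function $\varphi\in C_0^\infty((-1,1)^{n+1})$ with integral $1$. Let $P_k$ be convolution with $2^{kd}\varphi(2^kx,4^kt)$, and put $\Delta_k:=P_{k+1}-P_k$. We claim that for $h\in\{b_1,\dots,b_n\}$, $F\in C_0^\infty(\ree)$ and $i\in\{0,1\}$,
\begin{equation}\label{para}
\sum_k|h(P_{k+i}F\,\Delta_kv)|\lesssim\|F\|_2\|\DD v\|_2 .
\end{equation}

Let $m_Q:=\ell(Q)^{2-d}\sup_\theta|h(\theta)|^2$, where $\theta$ runs over the bumps adapted to $Q$. For a finite sum of bumps adapted to cubes $R\subseteq Q$, condition \eqref{bmo} on $3Q$ and Lemma \ref{bumps} give
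\[
\Bigl|h\Bigl(\sum_Rc_R\theta_R\Bigr)\Bigr|^2\lesssim|Q|\sum_R|c_R|^2\ell(R)^{d-2}.
\]
By duality, $\sum_{R\subseteq Q}m_R\lesssim|Q|$ in each grid.

Let $Q\in\cQ_\ell$ with $\ell=2^{-k}$, and put $\beta_Q^*(v):=\ell^{-1}\|v-p_Qv\|_{L^2(3Q)}$. The operator $\Delta_k$ annihilates $p_Qv$. Hence $\eta_QP_{k+i}F\,\Delta_kv$ is a bump adapted to $Q$, multiplied by a number of size
\[
\lesssim\ell^{1-d/2}\beta_Q^*(v)(|F|)_{3Q}\lesssim\ell^{1-d/2}\beta_Q^*(v)(\mathcal MF)_Q .
\]
Here $\mathcal M$ is the parabolic Hardy--Littlewood maximal operator. The left-hand side of \eqref{para} is thus bounded by a constant times $\sum_Qm_Q^{1/2}(\mathcal MF)_Q\beta_Q^*(v)$, summed over all grids. The Cauchy--Schwarz inequality, \eqref{CE} and Lemma \ref{dorr} prove \eqref{para}.

Now put $I_k:=\sum_jb_j(P_kv\,\partial_jP_ku)$. As $k\to\infty$, $I_k$ tends to $\sum_jb_j(v\,\partial_ju)$. As $k\to-\infty$, the function $P_kv\,\partial_jP_ku$ is $O(2^{k(2d+1)})$ times a bump adapted to a cube of size $2^{-k}$. By \eqref{bmo}, $I_k=O(2^{k(d+2)})\to0$. Since $b$ is divergence-free,
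\[
I_{k+1}-I_k=\sum_j\bigl(b_j(P_k\partial_ju\,\Delta_kv)-b_j(P_{k+1}\partial_jv\,\Delta_ku)\bigr).
\]
Summing over $k$ and applying \eqref{para} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
An integration by parts shows that $\sum_j\partial_jb_j=0$ and
\begin{equation}\label{split}
a(u,v)=\sum_{i,j}\langle A^s_{ij}\partial_ju,\partial_iv\rangle+\sum_j\langle b_j\partial_ju,v\rangle .
\end{equation}
Lemma \ref{drift}, applied to each matrix entry, shows that (iii) implies (iv). Theorem \ref{main} and \eqref{fact} show that (iv) implies (i). Since $|\langle\partial_tu,v\rangle|\le\|\DD u\|_2\|\DD v\|_2$, (i) implies (ii).

Assume (ii). By testing with functions which have only one nonzero component, we may work entry by entry and take $N=1$. Let $\omega\in\R^n$ be a unit vector and let $\phi,\chi\in C_0^\infty(\ree)$. Apply (ii) to $u=e^{ik\omega\cdot x}\phi$ and $v=e^{ik\omega\cdot x}\chi$, divide by $k^2$, and let $k\to\infty$. The distribution $h:=\sum_{i,j}A^s_{ij}\omega_i\omega_j$ then satisfies
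\[
|h(\phi\bar\chi)|\le C\|\phi\|_2\|\chi\|_2 .
\]
Multiplication by $h$ is thus bounded on $L^2$, so $h\in L^\infty$. By polarization, $A^s_{ij}\in L^\infty$.

It follows that the last sum in \eqref{split} is also bounded by $C\|\DD u\|_2\|\DD v\|_2$, with a new constant $C$. Given a cube $Q$, take $u=\theta_Q\,(x-x_Q)_j$, where $\theta_Q$ is the cutoff from the proof of Lemma \ref{cap}. Then $\nabla u$ is the $j$-th coordinate vector on $Q$, and $\|\DD u\|_2\lesssim|Q|^{1/2}$. Testing against $v\in C_0^\infty(Q)$ gives \eqref{bmo} for $b_j$. This proves (iii).
\end{proof}

\end{document}
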